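\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Endpoint ergodic theorems along primes of the form $x^2+ny^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that ergodic averages along polynomial values of primes of the form $x^2+ny^2$ converge almost everywhere for functions in $L\log L$, and that their maximal operator has $L^q$ norm of exact order $1/(q-1)$ as $q\to1$. The same holds for polynomial values of all primes and of all integers. For the primes themselves we prove a restricted weak type $(1,1)$ inequality, and show that convergence holds on $L(\log\log^*L)^\alpha$ if and only if $\alpha\ge1$. The main tool is an $L^1$ sampling theorem for trigonometric polynomials with rational frequencies.
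\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Birkhoff's theorem holds for every integrable function, but its arithmetic analogues need more integrability. This paper asks how much more. Let $\PP$ be the set of primes, fix $n\ge1$, and let $\PP_n$ be the set of primes of the form $x^2+ny^2$. Throughout, $\cA$ is one of $\PP_n,\PP,\NN$, the polynomial $P\in\ZZ[x]$ has degree $d\ge1$, and $(X,\mu,T)$ is an invertible $\sigma$-finite measure-preserving system. Put
\[
A_Nf(x)=\frac1{|\cA\cap[1,N]|}\sum_{m\in\cA,\ m\le N}f(T^{P(m)}x),\qquad A^*f=\sup_NA_N|f|.
\]
The following theorem is due to Bourgain \cite{Bo} for $\NN$, to Wierdl \cite{Wi} and Nair \cite{Na} for $\PP$, and to Fornal \cite{Fo} for $\PP_n$.

\begin{thm}\label{old}
If $1<q<\infty$ and $f\in L^q(X)$, then $A_Nf$ converges almost everywhere.
\end{thm}

The statement fails at $q=1$ for the squares \cite{BM}, for $\PP$ \cite{LV} and for $\PP_n$ \cite{Fo}. Our first result extends it to $L\log L$, for every polynomial.

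\begin{thm}\label{poly}
We have
\begin{equation}\label{LlogL}
\int_X(A^*f-3)_+\,d\mu\lesssim\int_{|f|>1}|f|\log(2|f|)\,d\mu,\qquad
\|A^*f\|_q\lesssim\frac{\|f\|_q}{q-1}\quad(1<q\le2),
\end{equation}
with constants depending only on $P$ and $\cA$. Both the logarithm and the factor $1/(q-1)$ are of optimal order. If $\int|f|\log(2+|f|)\,d\mu<\infty$, then $A_Nf$ converges almost everywhere.
\end{thm}

In degree one we can go much further. Let $H_0=1$ and $H_{k+1}=2^{H_k}$, and let $\log^*t$ be the least $k\ge0$ with $t\le H_k$. Write
\[
\psi_1(t)=\log(2+\log^*t),\qquad \psi_2(t)=\log\log\log\log(t+10^7).
\]

\begin{thm}\label{linear}
Let $d=1$. Then $\mu\{A^*\one_E>\lambda\}\lesssim\mu(E)/\lambda$ for all measurable $E$ and $\lambda>0$, and
\[
\mu\{A^*f>1\}\lesssim\int_X|f|\,\psi_1(|f|)\,d\mu .
\]
If this integral is finite, then $A_Nf$ converges almost everywhere.
\end{thm}

Our last result shows that the power of $\psi_1$ cannot be lowered, and that the restriction to degree one cannot be dropped.

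\begin{thm}\label{div}
Let $\cA$ be $\PP_n$ or $\PP$, let $P(x)=x^d$ with $d\in\{1,2\}$, and let $0\le\alpha<1$. There are an ergodic probability system and $f\ge0$ with $\int f\psi_d(f)^\alpha\,d\mu<\infty$ such that $\limsup_NA_Nf=\infty$ almost everywhere.
\end{thm}

For $d\ge2$ the inequalities \eqref{LlogL} are sharp, but we do not determine the largest class on which convergence holds. The closest earlier results known to us are these.
\begin{enumerate}
\item For $\cA=\PP$ and $d=1$, Trojan \cite{Tr} proved convergence on $L(\log L)^2\log\log L$, with the restricted weak type bound $\lambda^{-1}\log^2(e/\lambda)$. Lacey, Mousavi and Rahimi \cite{LMR} removed one logarithm under GRH.
\item For squares of primes, Mousavi \cite{Mo} bounded the $L^q$ norm of $A^*$ by $\exp(\frac C{q-1}\log\frac e{q-1})$ and obtained convergence in an Orlicz class near $L^1$. He left open the optimal dependence on $q$, which Theorem \ref{poly} determines.
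\item Transference between $\ZZ$ and adelic groups in $L^q$, $q>1$, is provided by Ionescu--Wainger theory \cite{IW,Ta,KMSZ}. Its constants grow rapidly as $q\to1$.
\end{enumerate}

Our substitute for that theory is Theorem \ref{sampling}. It says that trigonometric polynomials with denominators at most $Q$ have nearly the same distribution on any interval of length $\exp(\log^{16}Q)$ as on a full period, with an error measured in $L^1$. Its proof is in the spirit of ``bounded independence plus noise'' \cite{HLV}, and uses Markov's inequality in the noise parameter, a device found for example in \cite{EI}.

Sampling alone gives Theorem \ref{poly} with a power of the logarithm. To reach the first power we split $f$ into pieces that do not concentrate on subprogressions, as is done for rectangles in \cite{GLMWZ}. To these we apply a variant of the level inequalities of Keller, Lifshitz and Marcus \cite{KLM} and of Green and Sawhney \cite{GS}. In degree one we combine sampling with the correlation method of Urban--Zienkiewicz \cite{UZ} and Christ \cite{Ch}. Theorem \ref{div} rests on a quantitative version of the mechanism of Buczolich--Mauldin \cite{BM} and LaVictoire \cite{LV}.

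\subsection{Structure of paper}
Sections \ref{s2} and \ref{s3} contain the number theory. Section \ref{s4} proves the sampling theorem and Section \ref{s5} the level inequality. Theorems \ref{poly}, \ref{linear} and \ref{div} are proved in Sections \ref{s6}, \ref{s7} and \ref{s8}.

\section{Number theory tools}\label{s2}

\subsection{Notation}
By Calder\'on's transference principle \cite{Ca}, it suffices to prove our maximal inequalities for $f\ge0$ on $\ZZ$ with $Tx=x+1$. Replacing $T$ by $T^{-1}$, we assume that $P$ has positive leading coefficient. Constants may depend on $P$ and $\cA$. The letter $p$ denotes a prime, $\omega(q)$ counts distinct prime factors, $e(t)=e^{2\pi it}$, and $\EE_I$ is the average over $I$.

An integral without a domain is taken over $\Zh=\prod_p\ZZ_p$ with Haar probability measure. Periodic functions on $\ZZ$ are regarded as functions on $\Zh$. For $\xi\in\QQ/\ZZ$, with denominator $q(\xi)$, put
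\[
\hat h(\xi)=\int h(y)e(-\xi y)\,dy,\qquad \hat g_I(\xi)=\EE_{x\in I}\,g(x)e(-\xi x).
\]
Let $h^{\le Q}$ be the part of the Fourier series of $h$ with $q(\xi)\le Q$, and let $\cT_Q$ be the space of real $h$ with $h=h^{\le Q}$. There are at most $Q^2$ such frequencies, and $|\EE_Ie(\xi\,\cdot)|\le q(\xi)/|I|$ for an interval $I$ and $\xi\ne0$. If $|I|\ge Q^2$, the large sieve \cite[Ch.~7]{IK} gives
\begin{equation}\label{LS}
\sum_{q(\xi)\le Q}|\hat g_I(\xi)|^2\le2\EE_I|g|^2,\qquad \EE_Ih^2\le2\int h^2\quad(h\in\cT_Q).
\end{equation}

Let $I_j(x)$ be the dyadic interval of length $2^j$ containing $x$, and let $I_j'(x)=I_j(x)+\{2,3,4\}2^j$. Define
\[
E_j[\kappa]f(x,y)=\EE_{m\in I'_j(x)}f(m)\kappa(m-y),\qquad E_j[\kappa]f(x)=E_j[\kappa]f(x,x).
\]
The second operator involves only the values of $\kappa$ on $J_j=[2^j,5\cdot2^j]$. Working on each dyadic interval separately gives
\begin{equation}\label{norms}
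\|E_j[\kappa]\|_{1\to1}\lesssim\EE_{J_j}|\kappa|,\qquad
\|E_j[\kappa]\|_{2\to2}\lesssim\sup_\alpha|\EE_{J_j}\kappa\,e(\alpha\,\cdot)|,
\end{equation}
and, by \eqref{LS},
\begin{equation}\label{norm2}
\|E_j[\kappa]\|_{2\to2}\lesssim\|\hat\kappa\|_\infty\qquad(\kappa\in\cT_Q,\ Q^2\le2^j).
\end{equation}
These bounds hold for counting measure. They also hold for the mean $\EE$ over a period, when $f$ has period divisible by $2^j$.

\subsection{Sieve majorants}
Let $\Lambda_w$ be the indicator of the integers with no prime factor $p\le w$, normalized to have mean $1$. We use the Brun--Hooley sieve \cite{FH}.

\begin{lem}\label{sieve}
For large $w$ there is $\theta_w\in\cT_{\exp(\log^3w)}$ such that $\theta_w-\Lambda_w$ is nonnegative and has mean at most $w^{-10}$, both on $\Zh$ and on every interval $[1,N]$. Moreover $\int\theta_w^2\lesssim\log w$.

Fix $0<\sigma<1$. If $j$ is large, $w\le\exp(j^{1/3})$ and $z=2^{\sigma j/20}$, there is $\gamma\ge0$ with $\int\gamma=1$ such that $\beta=\theta_w\gamma$ has the following properties.
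\begin{enumerate}
\item Each of $\theta_w,\gamma,\beta$ has the form $\sum_l\lambda_l\one_{l\mid m}$, with $l\le2^{\sigma j/2}$ squarefree and $|\lambda_l|\lesssim j$. Only primes $p\le w$ occur in $\theta_w$, and only primes in $(w,z]$ occur in $\gamma$.
\item $\gamma(m)\asymp j/\log w$ if $m$ has no prime factor in $(w,z]$. In particular $\beta(p)\gtrsim j$ for $p>z$.
\item $\int\beta^2\lesssim j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal P$ be a finite set of primes, let $v(m)$ count those dividing $m$, and let $k$ be even. The sum $s_{\mathcal P,k}=\sum_{i\le k}(-1)^i\binom vi$ equals $1$ if $v=0$ and $\binom{v-1}k$ otherwise. Hence
\[
0\le s_{\mathcal P,k}-\one_{v=0}\le\binom v{k+1},\qquad
\int\binom v{k+1}^2\le e^{-6k}\int(4e^6)^v\le e^{-6k}\exp\Big(C\sum_{p\in\mathcal P}\frac1p\Big).
\]
The mean of $\binom v{k+1}$ on $[1,N]$ is at most its integral, since it is a sum of functions $\one_{l\mid m}$. So we may take $\theta_w=\Lambda_w(1)s_{\mathcal P,k}$ with $\mathcal P=\{p\le w\}$ and $k=2\lceil\log w\rceil$. Its moduli are at most $\exp(3\log^2w)$.

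For $i\ge1$ let $\mathcal P_i$ consist of the primes $p>w$ in $(z^{2^{-i}},z^{2^{1-i}}]$. By the display, the first two moments of $s_{\mathcal P_i,2i}$ are $\prod_{\mathcal P_i}(1-1/p)$ times a factor in $[1,1+O(e^{-12i})]$. Thus both moments of $\prod_is_{\mathcal P_i,2i}$ are $\asymp\log w/j$, and its moduli are at most $z^8$. Normalize this product to obtain $\gamma$.
\end{proof}

\section{Major and minor arc analysis}\label{s3}

In this section $d\ge2$. If $q(\xi)=p^a>1$, then uniformly in $\zeta$
\begin{equation}\label{local}
\Big|\int e(\xi P(m)+\zeta m)\,dm\Big|\lesssim p^{-\max(1/2,\,a/d)}.
\end{equation}
The bound $p^{-a/d}$ is Hua's \cite[Ch.~I]{Hu}, and $p^{-1/2}$ for $a=1$ is Weil's \cite[Ch.~11]{IK}. For $a\ge2$, shifting $m$ by multiples of $p^{a-1}$ shows that only $O(1)$ classes modulo $p$ contribute, which gives $O(1/p)$.

Let $\nu$ be the image under $P$ of Haar probability measure on $\Zh^\times$. For periodic $u$, let $\nu_u$ be the image of $u(m)\,dm$. Expanding $\one_{p\mid m}$ in characters and using the Chinese remainder theorem, we get
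\begin{equation}\label{gauss}
|\hat\nu(\xi)|\le G(q(\xi)),\quad |\hat\nu_u(\xi)|\lesssim j^2G(q(\xi)),\quad
G(q):=\prod_{p^a\|q}Cp^{-\max(1/2,\,a/d)}\lesssim q^{-1/(2d)},
\end{equation}
for every divisor sum $u$ of the form in Lemma \ref{sieve}(1).

Define $K_u(t)=u(m)P'(m)$ if $t=P(m)$ with $m$ large and positive, and $K_u(t)=0$ otherwise.

\begin{lem}\label{arcs}
There is $0<\sigma\le1/(10d)$ such that, if $u\in\cT_{2^{\sigma j}}$ and $\int|u|\le2$, then
\[
\big\|E_j[K_u-\nu_u^{\le2^{j/10}}]\big\|_{2\to2}\lesssim2^{-\sigma j}.
\]
\end{lem}

\begin{proof}
Put $L=2^j$, $Q=L^{1/10}$ and $\rho=1/(10d)$. We have $\sum|\hat u|\le2L^{2\sigma}$. By \eqref{norms}, it therefore suffices to treat $u=e(\zeta\,\cdot)$ with $q(\zeta)\le L^\rho$, and to show that
\[
\Sigma_1=\sum_{t\in J_j}K_u(t)e(-\alpha t),\qquad\Sigma_2=\sum_{t\in J_j}\nu_u^{\le Q}(t)e(-\alpha t)
\]
differ by $O(L^{1-c})$ for some $c=c(d)>0$. Write $\alpha=\xi+\vartheta$, where $\xi$ is the nearest fraction with $q(\xi)\le Q$. The other such fractions are at distance at least $Q^{-2}/2$ from $\alpha$, so
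\[
\Sigma_2=\hat\nu_u(\xi)\int_L^{5L}e(-\vartheta t)\,dt+O(Q^4).
\]
Suppose $q(\xi)\le L^\rho$ and $|\vartheta|\le L^{\rho-1}$. Split $m$ into classes modulo $q(\xi)q(\zeta)$ and compare sums with integrals. This gives the same main term for $\Sigma_1$, with error $O(L^{1-1/d+3\rho})$.

Otherwise the main term is $O(L^{1-c})$, by \eqref{local} or by the decay of the integral. Dirichlet's theorem then gives a reduced fraction with $|\alpha-a/q|\le q^{-2}$ and $L^\rho<q\le L^{1-\rho}$. Weyl's inequality \cite[Ch.~8]{IK} and partial summation yield $\Sigma_1=O(L^{1-c})$.
\end{proof}

\section{Sampling in $L^1$}\label{s4}

\begin{thm}\label{sampling}
Let $Q$ be large, let $h_1,\dots,h_J\in\cT_Q$ with $J\le Q^2$, and put $|h|=\max_i|h_i|$. If $I$ is an interval with $\log|I|\ge\log^{16}Q$, then for every $\lambda\ge0$
\[
\Big|\EE_I(|h|-\lambda)_+-\int(|h|-\lambda)_+\Big|\le(\log Q)^{-3}\int|h|.
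\]
\end{thm}

Let $U_s$ be the Fourier multiplier $q(\xi)^{-s}$ on $\Zh$. It is convolution with a probability measure. To see this, choose independent integers $a_p\ge0$ with $\Pr(a_p\ge a)=p^{-as}$, and then a uniform element of $\prod_pp^{a_p}\ZZ_p$. The key point is that a little of this noise almost restores the positivity lost in truncating a Fourier series.

\begin{lem}\label{positive}
Let $0<t\le1$, $\ell\in\NN$, $Z=\exp(5\ell^3/t^2)$ and $|I|\ge Z^2$. Put $\Pi g=\sum_{q(\xi)\le Z}\hat g_I(\xi)e(\xi\,\cdot)$. If $g:I\to[0,1]$ and $s\ge t$, then
\[
\int(U_s\Pi g)_-\le10\cdot4^{-\ell}.
\]
\end{lem}

\begin{proof}
Put $\phi=\Pi g$, $\eta=4^{-\ell}$, $\tau=t/\ell$, $Z_1=\eta^{-1/\tau}$ and $Z_2=(Z_1/\eta)^{1/\tau}$. Then $Z_1Z_2\le Z$ and $\|\phi\|_2\le2$.

Let $v=U_\tau u$ with $0\le u\le1$, and let $v_i=v^{\le Z_i}$. We have $\|v-v_i\|_2\le Z_i^{-\tau}$ and $\|v_1\|_\infty\le Z_1$. Therefore
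\[
v^2-v_1v_2=v(v-v_1)+v_1(v-v_2)
\]
has $L^2$ norm at most $2\eta$. Since $v_1v_2\in\cT_Z$, \eqref{LS} gives
\[
\int\phi v_1v_2=\EE_I\,gv_1^2+\EE_I\,gv_1(v_2-v_1)\ge-2\eta .
\]
Thus $\int\phi v^2\ge-6\eta$. This applies to every translate of $v$, so $\int(U_s\phi)v^2\ge-6\eta$ for all $s\ge0$.

Now take $u=\one_{U_{s+\tau}\phi<0}$. As $0\le v-v^2\le\frac14$,
\[
\int(U_{s+\tau}\phi)_-=-\int(U_s\phi)v\le-\int(U_s\phi)(v-v^2)+6\eta\le\frac14\int(U_s\phi)_-+6\eta .
\]
Iterating $\ell$ times proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sampling}]
Normalize $\int|h|=1$. Then $\sum_\xi|\hat h_i(\xi)|\le Q^2$, so we may assume $\lambda\le Q^2$. We use Lemma \ref{positive} with $\ell=\lceil10\log Q\rceil$ and $t=c(\log Q)^{-6}$, where $c$ is a small absolute constant. Note that $|I|\ge Z^5$.

List the functions $\lambda,\pm h_1,\dots,\pm h_J$ as $\phi_i$, and put $F_s=\max_iU_s\phi_i$. Then $0\le F_0-\phi_i\le2Q^2$. Estimating each Fourier coefficient shows that $\Pi\phi_i=\phi_i+O(1/Z)$ and $\Pi1=1+O(1/Z)$ uniformly.

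Let $s\ge t$. Partition $I$ according to which $i$ attains $F_s$, and let $g_i$ be the indicators of the parts. Lemma \ref{positive} gives
\begin{equation}\label{up}
\EE_IF_s=\sum_i\int(U_s\Pi g_i)\phi_i=\int(U_s\Pi1)F_0-\sum_i\int(U_s\Pi g_i)(F_0-\phi_i)\le\int F_0+O(1/Q).
\end{equation}
In the other direction, $F_s\le U_s\Pi F_0+\sum_i(U_s\Pi(F_0-\phi_i))_-+O(1/Z)$. Hence the lemma also gives
\begin{equation}\label{down}
\int F_s\le\EE_IF_0+O(1/Q).
\end{equation}

It remains to remove the noise. On $J$-tuples use the norm $\|h\|=\EE_I|h|+\int|h|$. By \eqref{up} with $\lambda=0$, we have $\|U_sh\|\le3$ for $s\ge t$. On $[0,1/\log Q]$ the map $s\mapsto U_sh$ is within $2Q^2/\ell!\le1/Q$ of its Taylor polynomial $\pi(s)$ of degree $\ell$. Let $B$ be the maximum of $\|\pi(s)\|$ on that interval. Markov's inequality for polynomials, applied after pairing with a linear functional, gives $\|\pi'(s)\|\le2\ell^2B\log Q$ there. Thus $B\le4+2t\ell^2B\log Q$, and so $B\le5$. Consequently
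\[
\|U_th-h\|\le10t\ell^2\log Q+1/Q\le\tfrac12(\log Q)^{-3}.
\]
Since $F_0=\lambda+(|h|-\lambda)_+$ and $|F_t-F_0|\le|U_th-h|$, the theorem follows from \eqref{up} and \eqref{down}.
\end{proof}

In the next corollary and in Proposition \ref{main}, $f:\ZZ\to[0,1]$ has period a power of two. By monotone convergence we consider only finitely many scales $j$, and we enlarge the period so that each $2^j$ divides it.

\begin{cor}\label{model}
Let $Q$ be a large integer. Suppose that $\kappa(a+M\,\cdot)\in\cT_Q$ for every $a$, and that $2^{j_0}\ge2M\exp(\log^{16}Q)$. Then for all $\delta>0$
\begin{equation}\label{modelL1}
\EE\sup_{j\ge j_0}|E_j[\kappa]f|\lesssim\delta+\log(2+\|\kappa\|_\infty/\delta)\,\EE|E_{j_0}[\kappa]f|.
\end{equation}
If $M=1$, the left side is also $O(\|\hat\kappa\|_\infty)$.
\end{cor}

\begin{proof}
Let $u(x,y)=|E_{j_0}[\kappa]f(x,y)|$, and let $u^*$ be its Hardy--Littlewood maximal function in $x$. Since $I_j'(x)$ is tiled by intervals $I'_{j_0}(x')$, we have $\sup_j|E_j[\kappa]f(x,y)|\lesssim u^*(x,y)$.

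The functions $E_j[\kappa]f(x,\cdot)$ do not change as $x$ runs through a dyadic interval of length $2^{j_0}$. For $j\le j_0+2Q$, apply Theorem \ref{sampling} with $\lambda=0$ on each class modulo $M$ in that interval. For larger $j$, use intervals of length $2^{j_0+2Q}$. This exceeds the period $M\operatorname{lcm}(1,\dots,Q)$, so a nonnegative function with that period has average at most twice its integral.

It follows that the left side of \eqref{modelL1} is $\lesssim\EE\int u^*$. Theorem \ref{sampling} also gives $\EE\int u\lesssim\EE|E_{j_0}[\kappa]f|$. Integrating the weak $(1,1)$ inequality for $u^*$ from $\delta$ to $\|\kappa\|_\infty$ proves \eqref{modelL1}. If $M=1$, then $\|u^*\|_2\lesssim\|u\|_2\lesssim\|\hat\kappa\|_\infty$ by \eqref{LS}.
\end{proof}

\section{A level inequality}\label{s5}

We begin with a moment bound of Rosenthal type; compare \cite{KLM}.

\begin{lem}\label{moment}
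Let $m\in\NN$, and let $\phi=\sum_A\phi_A$ be a finite sum over sets of at most $k$ primes. Suppose that $\phi_A$ is a real locally constant function of $y_A=(y_p)_{p\in A}$, with mean zero in each of these variables. If
\[
\alpha_D(y_D)^2:=\sum_{A\supset D}\int\phi_A^2\,dy_{A\setminus D}\le m^{-|D|}\Gamma
\]
for all $D$ and $y_D$, then $\|\phi\|_{2m}^2\le(Cm)^k\Gamma$.
\end{lem}

\begin{proof}
A tuple $(A_1,\dots,A_{2m})$ contributes to $\int\phi^{2m}$ only if each of its primes occurs at least twice. Write $A_i=A_i'\sqcup B_i$, where $A_i'$ holds the primes occurring for the first time. Let $D_i\subset B_i$ hold those that have already occurred twice. By Cauchy--Schwarz, $\int\phi^{2m}\le(\Sigma_1\Sigma_2)^{1/2}$, where
\[
\Sigma_1=\sum\int\prod_im^{-|B_i|}\frac{\phi_{A_i}^2}{\alpha_{B_i}^2},\qquad
\Sigma_2=\sum\int\prod_im^{k-|A_i'|}\alpha_{B_i}^2.
\]
The sums run over contributing tuples, and $0/0=0$. We use repeatedly that the sum of $m^{-|B|}$ over the subsets $B$ of a set of size at most $2mk$ is at most $e^{2k}$.

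In $\Sigma_1$ take $i=2m,\dots,1$ in turn. Summing over $A_i'$ and integrating its variables gives at most $1$. Summing over $B_i$ then gives at most $e^{2k}$. So $\Sigma_1\le e^{4mk}$.

In $\Sigma_2$ first sum over all $A_i'\subset\bigcup_lB_l$, at cost $e^{4mk}$. The sets $B_i\setminus D_i$ are disjoint, and $D_i\subset\bigcup_{l<i}B_l$. Moreover
\[
\sum_{B\supset D}\int\alpha_B^2\,dy_{B\setminus D}\le2^k\alpha_D^2\le2^km^{-|D|}\Gamma.
\]
Taking $i=2m,\dots,1$ in turn, we get $\Sigma_2\le(2^ke^{4k}m^k\Gamma)^{2m}$.
\end{proof}

\begin{prop}\label{level}
Let $\mathcal Q\subset[1,R]$ consist of integers with at most $k$ distinct prime factors, and at most $k'\ge k$ counted with multiplicity. Let $m\in\NN$, let $I$ be an interval with $|I|\ge R^{4m}$, and let $g:I\to[0,1]$. Suppose $l\,\EE_I(g\one_{a\bmod l})\le\Delta$ for all $a$ and all $l\le R$. Then
\[
\sum_{q(\xi)\in\mathcal Q}|\hat g_I(\xi)|^2\lesssim C^{k'}m^k\Delta^2(R/\Delta)^{1/m}.
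\]
\end{prop}

\begin{proof}
Let $\phi=\sum_{q(\xi)\in\mathcal Q}\hat g_I(\xi)e(\xi\,\cdot)$, which we may assume nonzero. Define
\[
\partial_{b,a}\phi=\sum_{(q(\xi),b)=1}\ \sum_{q(\zeta)=b}\hat\phi(\zeta+\xi)e(\zeta a)e(\xi\,\cdot).
\]
Choose $b,a$ to maximize $m^{\omega(b)}\|\partial_{b,a}\phi\|_2^2$, and put $h=\partial_{b,a}\phi$. Then $\|\phi\|_2^2\le m^{\omega(b)}\|h\|_2^2$. Each $\partial_{b',a'}h$ either vanishes or equals some $\partial_{bb',a''}\phi$ with $(b,b')=1$. Hence $\|\partial_{b',a'}h\|_2^2\le m^{-\omega(b')}\|h\|_2^2$.

Write $h=\sum h_A$ according to the set $A$ of primes dividing the denominator. With $y_D$ frozen, $\sum_{A\supset D}h_A$ is a sum of at most $2^{k'}$ functions $\partial_{b',a'}h$ with $\omega(b')=|D|$. So Lemma \ref{moment} applies with $\Gamma=4^{k'}\|h\|_2^2$, and
\[
\|h\|_{2m}\le C^{k'}m^{(k-\omega(b))/2}\|h\|_2 .
\]
Expanding in frequencies gives $\EE_Ih^{2m}\le\int h^{2m}+R^{4m}\|h\|_2^{2m}/|I|\le2\int h^{2m}$.

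Finally, $\|h\|_2^2=\EE_I\,g\,c_b(\cdot-a)\,h$, where $c_b$ is Ramanujan's sum. The function $|g\,c_b(\cdot-a)|$ is at most $R$. Its mean is at most $2^{k'}\Delta$, because $|c_b(x)|\le\sum_{l\mid b}l\one_{l\mid x}$. H\"older's inequality gives $\|h\|_2^2\lesssim2^{k'}\Delta(R/\Delta)^{1/(2m)}\|h\|_{2m}$, and the claim follows.
\end{proof}

\section{Proof of Theorem \ref{poly}}\label{s6}

\begin{prop}\label{main}
Let $d\ge2$, and let $f:\ZZ\to[0,1]$ have period a power of two. For all large integers $S$,
\[
\EE A^*f\lesssim S\,\EE f+2^{-S}.
\]
\end{prop}

\begin{proof}
The set $\PP_n$ has positive relative density in $\PP$, so that case follows from the case $\cA=\PP$, which we treat. For $\cA=\NN$, replace the weights $j\one_\PP$ and $\beta_j$ below by $1$ and $\Zh^\times$ by $\Zh$, and omit the conditions that $m$ be coprime to $M$ or $M'$.

Put $B_j=E_j[K_{j\one_\PP}]$. By a dyadic decomposition, $A^*f$ is dominated by $\sup_jB_jf$ plus finitely many translates of $f$. Let $\beta_j=\theta_{w_j}\gamma_j$ come from Lemma \ref{sieve}, with $w_j=\exp(j^{1/3})$ and $\sigma$ as in Lemma \ref{arcs}. For large $j$ we have $B_jf\lesssim E_j[K_{\beta_j}]f$. Both operators have bounded $L^1$ norm by \eqref{norms}. In particular, for any constant $C_0$, the scales $j\le C_0S$ contribute $O(S\,\EE f)$.

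\smallskip
\emph{\textbf{Step 1:} The scales $j\ge S^{17}$.}
For $i\ge0$ let $Q_i=2^{20dS2^i}$ and $\kappa_i=\nu^{\le Q_i}$. Let $i(j)$ be the least $i$ with $Q_i\ge j^{10d}$, so that $Q_{i(j)}\le w_j$. For $q(\xi)\le w_j$ we have $\hat\nu_{\beta_j}(\xi)=\hat\nu(\xi)+O(w_j^{-10})$. Lemma \ref{arcs}, \eqref{norm2} and \eqref{gauss} therefore give
\[
\|E_j[K_{\beta_j}-\kappa_{i(j)}]\|_{2\to2}\lesssim2^{-\sigma j}+w_j^{-10}+j^2Q_{i(j)}^{-1/(2d)}\lesssim j^{-2}4^{-S},
\]
which we sum over $j$. Write $\kappa_{i(j)}=\kappa_0+\sum_{1\le i\le i(j)}(\kappa_i-\kappa_{i-1})$. The $i$th difference occurs only when $j>Q_i^{1/(20d)}$. By the last part of Corollary \ref{model} it contributes $O(Q_{i-1}^{-1/(2d)})$, and these terms sum to $O(4^{-S})$.

At $j=S^{17}$ we have $i(j)=0$, so the display gives $\EE|E_j[\kappa_0]f|\lesssim\EE f+4^{-S}$. Now \eqref{modelL1} with $\delta=2^{-S}$ handles $\kappa_0$.

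\smallskip
\emph{\textbf{Step 2:} Decomposing $f$.}
It remains to treat $j_0:=C_0S\le j\le S^{17}$. Put
\[
\epsilon=\frac1{100d},\quad D=4^{S/\epsilon},\quad\delta=\frac{4^{-S}}D,\quad Q=\delta^{-4d},\quad
M_r=(r\operatorname{lcm}(1,\dots,S))^{200d}.
\]
The numbers $Q$ and $M_r$, for $r\le D$, are $2^{O(S)}$ independently of $C_0$. We choose the integer $C_0$ so that $2^{\sigma j_0/20}$ exceeds the fixed powers of these numbers that occur below.

Fix a dyadic interval $I$ of length $2^{j_0}$, and start with $g=f\one_I$. While $\EE_Ig>4^{-S}$, choose $r\ge1$ and a nonempty set $B=I\cap(a\bmod M_r)$ to maximize $r^{-\epsilon}\EE_Bg$. Remove $g\one_B$ from $g$, and call it a piece of type $r$. The maximum exceeds $4^{-S}$, so $r\le D$ and $\alpha:=\EE_Bg\ge4^{-S}$. Since $lM_r\mid M_{lr}$, maximality gives
\begin{equation}\label{spread}
l\,\EE_B(g\one_{b\bmod lM_r})\le2l^\epsilon\alpha\qquad(b\in\ZZ,\ l\le|B|).
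\end{equation}
Do this throughout one period and extend periodically. We obtain $f=f_0+\sum_{r=1}^Df_r$, where $f_r$ is the sum of the pieces of type $r$ and $\EE f_0\le4^{-S}$. The contribution of $f_0$ is $O(S^{17}4^{-S})$. It now suffices to prove
\begin{equation}\label{goal}
\EE\max_{j_0\le j\le S^{17}}B_jf_r\lesssim S\,\EE f_r+S^{17}\delta\qquad(1\le r\le D).
\end{equation}

\smallskip
\emph{\textbf{Step 3:} Separating the primes that divide $M=M_r$.}
Call $m$ good if $(m,M)=1$ and $p^a\nmid P'(m)$ whenever $p^{2a}\|M$. There are $O(S)$ such prime powers, and each satisfies $p^a\ge S^{50d}$. Factoring $P'$ over $\overline\QQ_p$ shows that $p^a\mid P'(m)$ holds with density $O(p^{-a/d})$. So the primes that are not good contribute to $B_j$ an operator of $L^1$ norm $O(jS^{-49})$, which can be summed over our range. The good primes are majorized by $u_j=\one_{\rm good}\beta_j$.

If $m$ is good, Hensel's lemma shows that $P$ maps the uniform measure on $m+p^a\ZZ_p$ to the uniform measure on a coset of $p^aP'(m)\ZZ_p\supset p^{2a}\ZZ_p$. Also, on good integers only the terms of $\beta_j$ with $(l,M)=1$ survive. Hence $\nu_{u_j}$ is the product of two factors. The first is an $M$-periodic density $\varrho\ge0$ with $\int\varrho\le1$. The second is a measure on $\prod_{p\nmid M}\ZZ_p$ with Fourier coefficients
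\[
G_j(\xi)=\int\beta_j(m)\one_{(m,M)=1}e(-\xi P(m))\,dm,\qquad (q(\xi),M)=1.
\]
By \eqref{gauss}, $|G_j(\xi)|\lesssim j^2G(q(\xi))$. Let $R=\lceil\exp(S^{1/20})\rceil$, and put
\[
\kappa_j'=\sum_{\substack{q(\xi)\le Q\\(q(\xi),M)=1}}G_j(\xi)e(\xi\,\cdot),\qquad
\kappa=\sum_{\substack{q(\xi)\le R\\(q(\xi),M)=1}}\hat\nu(\xi)e(\xi\,\cdot).
\]
Lemma \ref{arcs} and \eqref{norm2} give
\begin{equation}\label{approx}
\|E_j[K_{u_j}-\varrho\kappa_j']\|_{2\to2}\lesssim2^{-\sigma j}+j^2Q^{-1/(2d)}\lesssim\delta .
\end{equation}
Let $M'$ be the product of the primes $p>w_j$ dividing $M$, and let $c_j=\int\gamma_j\one_{(m,M')=1}$. Lemma \ref{sieve}(2) gives $c_j\asymp1$. Put $\chi_j=\kappa'_j-c_j\kappa$. Since $R\le w_j$, we have $\hat\chi_j(\xi)=O(w_j^{-10})$ for $q(\xi)\le R$.

\smallskip
\emph{\textbf{Step 4:} Discarding the denominators above $R$.}
We claim that
\begin{equation}\label{small}
\EE|E_j[\varrho\chi_j]f_r|\lesssim S^{-17}\EE f_r .
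\end{equation}
Consider a piece $g$ on $B=I\cap(a\bmod M)$, with mean $\alpha$. It contributes $\varrho(a-x)h(x)/(3\cdot2^j)$ on three intervals of length $2^j$, where $h(x)=\sum_{m\in B}g(m)\chi_j(m-x)$. By \eqref{LS} on each class modulo $M$, the $\ell^1$ norm of this contribution is $\lesssim\|h\|_{L^2(\Zh)}$. So it suffices to show that
\begin{equation}\label{energy}
\sum_\xi|\hat\chi_j(\xi)|^2|\hat g_B(\xi)|^2\lesssim S^{-34}\alpha^2 .
\end{equation}
The terms with $q(\xi)\le R$ contribute $O(R^2w_j^{-20}\alpha^2)$, which is acceptable.

Next take a dyadic $Y\in[R,2Q]$, and consider the $q\in(Y/2,Y]$ with $(q,M)=1$ and $\omega(q)=k$. Their prime factors exceed $S$, so they have at most $k'=\log Y/\log S$ of them, with multiplicity. A weighted geometric mean of the two exponents in \eqref{gauss} gives
\[
G(q)^2\lesssim C^kS^{-19k/20}Y^{-10\epsilon}.
\]
Identify $B$ with an interval, which permutes the fractions of denominator $q$. By \eqref{spread}, Proposition \ref{level} applies with
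\[
\Delta=2Y^\epsilon\alpha,\qquad m=\lceil(1+2S/\log Y)/\epsilon\rceil\lesssim S^{19/20}.
\]
Indeed $Y^{4m}\le2^{O(S)}\le|B|$. Also $(Y/\Delta)^{1/m}\le(4^SY)^{1/m}\le Y^\epsilon$. Hence the sum of $|\hat g_B(\xi)|^2$ over these denominators is $\lesssim C^{k'}S^{19k/20}Y^{3\epsilon}\alpha^2$. Since $C^{k'}\le Y^\epsilon$ for large $S$, they contribute $O(j^4Y^{-\epsilon}\alpha^2)$ to \eqref{energy}. Summing over $k\le\log Y$ and $Y\ge R$ proves \eqref{energy}.

\smallskip
\emph{\textbf{Step 5:} Sampling.}
By \eqref{approx} and \eqref{small},
\[
\EE\big|E_j[K_{u_j}]f_r-c_jE_j[\varrho\kappa]f_r\big|\lesssim S^{-17}\EE f_r+\delta.
\]
Taking $j=j_0$ shows that $\EE|E_{j_0}[\varrho\kappa]f_r|\lesssim\EE f_r+\delta$. Since $\log^{16}R\lesssim S^{4/5}$, Corollary \ref{model} applies to $\varrho\kappa$, with $R$ in place of $Q$, from the scale $j_0$ on. As $\|\varrho\kappa\|_\infty\le MR^2$, the logarithm in \eqref{modelL1} is $O(S)$. This proves \eqref{goal}.
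\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
We first show that for finite nonempty $E\subset\ZZ$ and $0<\lambda\le1$,
\begin{equation}\label{sets}
\sum_x(A^*\one_E(x)-\lambda)_+\lesssim|E|\log(2/\lambda).
\end{equation}
For $d=1$, integrate the restricted weak type bound of Theorem \ref{linear}, whose proof does not use this section.

For $d\ge2$ we may take $\lambda$ small and restrict $A^*$ to finitely many $N$. In a very large group $\ZZ/2^k\ZZ$, select each translate of $E$ independently with probability $\vartheta=\lambda^2/|E|$, and let $E'$ be their union. Its expected density is at most $\lambda^2$. With $a(t)=|\{A^*\one_E>t\}|$, every $x$ satisfies
\[
\Pr(A^*\one_{E'}(x)>t)\ge1-(1-\vartheta)^{a(t)}\ge\tfrac12\min(1,\vartheta a(t)).
\]
Proposition \ref{main} with $2^{-S}\asymp\lambda^2$ gives $\int_0^1\min(1,\vartheta a(t))\,dt\lesssim\lambda^2\log(1/\lambda)$. For small $\lambda$ this forces $\vartheta a(\lambda)<1$, and \eqref{sets} follows.

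For $f\ge0$ we have $f\le1+\sum_{i\ge0}2^i\one_{f>2^i}$, and hence
\[
(A^*f-3)_+\le\sum_{i\ge0}2^i(A^*\one_{f>2^i}-4^{-i})_+.
\]
Now \eqref{sets} gives the first inequality in \eqref{LlogL}. Apply it to $f/s$ and integrate against $s^{q-1}ds$. The result is $(q-1)^{-1}\|A^*f\|_q^q\lesssim(q-1)^{-2}\|f\|_q^q$, which gives the second.

For convergence, Theorem \ref{old} applies to $f\one_{|f|\le H}\in L^2$. By \eqref{LlogL} and scaling, $A^*(f\one_{|f|>H})\to0$ in measure as $H\to\infty$.

For optimality, fix $Y$ and let $H$ be large. The counting asymptotic for $\cA$ gives $A^*\one_{[0,H]}(-y)\gtrsim H/y$ for $H\le y\le YH$, on taking $P(N)$ close to $2y$. Since $Y$ is arbitrary, \eqref{sets} is sharp and $\|A^*\|_{q\to q}\gtrsim(q-1)^{-1/q}\asymp(q-1)^{-1}$.
\end{proof}

\section{Proof of Theorem \ref{linear}}\label{s7}

The case $\cA=\NN$ is classical. Passing to a power of $T$, we may assume that $P(x)=x$ and $\cA=\PP$. In this section $f\ge0$ is finitely supported, its norms refer to counting measure, and $B_j=E_j[j\one_\PP]$. Again $A^*f$ is dominated by $\sup_jB_jf$ plus finitely many translates of $f$, and any bounded number of scales is harmless. Call a set \emph{small} if its size is $O(\|f\|_1)$.

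\begin{lem}\label{reduce}
Suppose that $j^{10}\le w_j\le\exp(j^{1/3})$ for all $j$ in some set of large integers. Outside a small set, $B_jf\lesssim E_j[\Lambda_{w_j}]f+1$ for all these $j$.
\end{lem}

\begin{proof}
Let $f_j=f\one_{f\le2^j/j}$. Then $B_jf=B_jf_j$ for all $j$, outside a set of size
\[
\lesssim\sum_j(2^j/j)\,|\{f>2^j/j\}|\lesssim\|f\|_1.
\]
Take $\beta=\theta\gamma$ from Lemma \ref{sieve} with $w=w_j$ and $\sigma=1/100$, and put $D_j=\theta(\gamma-1)$. Then
\[
B_jf_j\lesssim E_j[\Lambda_{w_j}]f+E_j[\theta-\Lambda_{w_j}]f+|E_j[D_j]f_j|.
\]
The middle terms are summable in $\ell^1$ by \eqref{norms}.

Write $\gamma=\sum\lambda_l\one_{l\mid m}$, so that $\sum\lambda_l/l=1$. For $0<|t|<3\cdot2^j$,
\[
\Big|\int\gamma(y)\gamma(y+t)\,dy-1\Big|
=\Big|\sum_{l,l'}\frac{\lambda_l\lambda_{l'}}{ll'}\big((l,l')\one_{(l,l')\mid t}-1\big)\Big|
\lesssim j^4\sum_{b}\Big(\frac1{b^2}+\frac{\one_{b\mid t}}b\Big)\lesssim\frac{j^5}{w_j}.
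\]
Here $b>1$ runs over squarefree integers whose prime factors all exceed $w_j$. Thus $\int D_j(y)D_j(y+t)\,dy=O(j^{-2})$ for these $t$, while $\int D_j^2\lesssim j$. Averages over intervals of length $2^j$ differ from these integrals by $O(2^{-j/2})$.

Let $I=I_j(x)$ and $I'=I_j'(x)$, and suppose $\EE_{I'}f\le1$. Expanding the square gives
\[
\sum_I|E_j[D_j]f_j|^2\lesssim j2^{-j}\sum_{I'}f_j^2+j^{-2}\sum_{I'}f .
\]
The sum of the right side over all $I$ and $j$ is $O(\|f\|_1)$. The points $x$ at which some $\EE_{I'_j(x)}f$ exceeds $1$ form a small set, so Chebyshev's inequality finishes the proof.
\end{proof}

\begin{lem}\label{block}
There is a constant $C$ such that, for large $w$, the set where $B_jf>C$ for some $j\in[\log^{50}w,\,w^{1/10}]$ is small.
\end{lem}

\begin{proof}
By Lemma \ref{reduce} with $w_j=w$, it suffices to bound the set where $\max_jE_j[\Lambda_w]f>2$. Let $j_0$ be the least scale in the range, and put
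\[
a(x)=\max_j\EE_{I_j'(x)}f,\qquad h(x,y)=\max_jE_j[\theta_w]f(x,y).
\]
Both are constant in $x$ on dyadic intervals $I$ of length $2^{j_0}$. The set $\{a>1\}$ is small, and $\Lambda_w\lesssim\log w$. So only intervals with $c/\log w\le a\le1$ matter, and their total length is $O(\|f\|_1\log w)$.

On such an interval $\int h\,dy\lesssim\log w$. Apply Theorem \ref{sampling} with $Q=\exp(\log^3w)$ and $\lambda=1,2$. Since $\one_{h>2}\le(h-1)_+-(h-2)_+\le\one_{h>1}$, we get
\[
|\{x\in I:h(x,x)>2\}|\le\sum_{x\in I}\int\one_{h(x,y)>1}\,dy+O(|I|\log^{-8}w).
\]
The errors sum to $O(\|f\|_1)$. For fixed $y$, the Hardy--Littlewood inequality gives $|\{x:h(x,y)>1\}|\lesssim\sum_mf(m)\theta_w(m-y)$. The integral of this in $y$ is $O(\|f\|_1)$.
\end{proof}

\begin{lem}\label{tail}
For large integers $w$, we have $|\{\sup_{j\ge2w}B_jf>C\}|\lesssim\|f\|_1+w^{-2}\|f\|_2^2$.
\end{lem}

\begin{proof}
Use Lemma \ref{reduce} with $w_j=j^{10}$, and let $v_i=w^{2^i}$. If $2v_i\le j<2v_{i+1}$, then $\Lambda_{w_j}\lesssim\Lambda_{v_i}$ by Mertens' theorem. Put $\kappa_0=\Lambda_w$ and $\kappa_i=\Lambda_{v_i}-\Lambda_{v_{i-1}}$. It suffices to estimate $\sum_{i\ge0}\sup_{j\ge2v_i}|E_j[\kappa_i]f|$.

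The period of $\kappa_i$ is at most $4^{v_i}$. So, as in Corollary \ref{model}, we may replace $(x,x)$ by $(x,y)$ and integrate in $y$, losing a factor $2$. The term $i=0$ is then of weak type $(1,1)$, as at the end of the previous proof.

For $i\ge1$, each nonzero Fourier coefficient of $\kappa_i$ is $\pm1/\varphi(q)$, where $q$ has a prime factor above $v_{i-1}$. The Hardy--Littlewood inequality in $x$ reduces the supremum to $j=2v_i$. Parseval's identity in $y$ then bounds the $\ell^2$ norm of the $i$th term by $O(\|f\|_2/v_{i-1})$. Sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
We claim that, uniformly in $H\ge1$,
\begin{equation}\label{height}
|\{A^*f>C\}|\lesssim\|f\|_1\quad\text{if $f$ takes values in }\{0\}\cup[H,4^H].
\end{equation}
The functions $B_jf$ with $2^j\le H$ are all supported in one set of size $O(H|\operatorname{supp}f|)$, which is small. Lemma \ref{tail} with $w\asymp4^H$ handles $j\ge2w$. A range in Lemma \ref{block} that starts at $J$ ends at $\exp(J^{1/50}/10)$. So for large $H$, three such ranges cover $\log_2H\le j\le2w$. For bounded $H$ only boundedly many scales remain. This proves \eqref{height}, and $f=C\one_E/\lambda$ gives the restricted weak type inequality.

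For general $f$ we sum over heights as in Stein and Weiss \cite{SW}. For $k\ge1$ let $f_k=f\one_{\log^*f=k}$. Since $k^2\le H_k$, \eqref{height} applies to $f_k/\lambda$ for all $\lambda\in[k^{-2},1]$. Integrating in $\lambda$ shows that
\[
g_k=(\min(A^*f_k,C)-Ck^{-2})_+\quad\text{satisfies}\quad\|g_k\|_1\lesssim\log(2+k)\|f_k\|_1.
\]
Outside the small set $\bigcup_k\{A^*f_k>C\}$ we have $A^*f\le1+2C+\sum_kg_k$. Chebyshev's inequality and a rescaling give the stated bound. Convergence follows by truncation, as in Section \ref{s6}.
\end{proof}

\section{Divergence near $L^1$}\label{s8}

Let $\cA$ and $P(x)=x^d$ be as in Theorem \ref{div}. We work on $\Zh$ with $Tx=x+1$, and write $\nu u(x)=\int u(x+t)\,d\nu(t)$. Let $Q$ be squarefree and coprime to $2n$. If $d=2$, suppose also that its prime factors are all $3\bmod4$. Then for large $N$ and every $Q$-periodic $u\ge0$,
\begin{equation}\label{equi}
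A_Nu\ge\tfrac12\nu u\qquad\text{provided that}\quad\log N\ge\begin{cases}Q,&d=1,\\ \log^3Q,&d=2.\end{cases}
\end{equation}
This follows from the prime number theorem for finite order Hecke characters of $\QQ$ or $\QQ(\sqrt{-n})$; see \cite[Ch.~5]{IK} and \cite[\S3]{Fo}. It has error $O(Ne^{-c\sqrt{\log N}})$ for all characters of modulus $O(\log N)$, and for non-real characters of modulus $O(\exp(\log^{1/3}N))$. Membership of $\PP_n$ is detected by ring class characters, which are unramified outside $2n$. When $d=2$, the class of $p^2\bmod Q$ is detected by characters of odd order. If such a character is nontrivial, its twists by ring class characters are non-real.

\begin{lem}\label{gadget}
Let $\eta>0$ be small and let $R\ge\eta^{-5}$ be an integer. There are a modulus $q$ as above, with all prime factors greater than $R$, and a $q$-periodic $b\ge0$, with the following properties. The function $h=\nu b$ is integer-valued, and $W=\{h\ge1\}$ satisfies:
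\begin{enumerate}
\item each of $\Pr(W)$, $\int h$ and $\int h^2$ is $\eta+O(\eta^2)$;
\item $\Pr(x\notin W\text{ and }x+[1,R]\text{ meets }W)\le\eta^2$;
\item $\|\nu\one_W-\Pr(W)\|_2\lesssim\eta^2$.
\end{enumerate}
Moreover $q\le\exp\exp(R^3)$ if $d=1$, and $\log q\lesssim\log^2R$ if $d=2$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the set of $d$th powers of units modulo $q$, and let $V=|\Lambda|/q$. If $d=1$, put $s=R^2$ and form $q$ by multiplying the consecutive primes above $s$ until $V\le\eta/s$. Mertens' theorem gives the bound on $q$. If $d=2$, let $q$ be a product of $\lceil2\log_2R\rceil$ primes $3\bmod4$ in $(R,2R]$, and put $s=\lfloor\eta/V\rfloor$. In both cases $V\le R^{-2}$ and $sV=\eta+O(\eta^2)$.

Take $b=|\Lambda|\one_{[1,s]+q\ZZ}$, so that $h(x)=|\{1\le t\le s:t-x\in\Lambda\}|$. The density of $\Lambda\cap(\Lambda+t)$ is $O(V^22^{\omega((t,q))})$ for $0<|t|<s$. For $d=1$ it equals $\prod_{p\mid q}(1-2/p)$. For $d=2$ the local count is $p/4+O(1)$ when $p\nmid t$. Hence
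\[
\int h(h-1)\lesssim s^2V^2\prod_{p\mid q,\ p\le s}(1+1/p)\lesssim\eta^2,
\]
which gives (1). The event in (2) forces $t-x\in\Lambda$ for some $-R<t\le0$, so its probability is at most $RV$. Finally, (3) holds because the nontrivial Fourier coefficients of $\nu$ modulo $q$ are $O(R^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{div}]
Let $r$ be large and put $\eta=r^{-2}$. Consider the tree of binary words, where a word becomes a leaf once it has $r$ ones or length $2r^3$. It has $\exp(O(r\log r))$ vertices. Order them so that the subtree at $v0$ precedes $v$, and $v$ precedes the subtree at $v1$.

Go through the vertices in this order. At $v$, let $N_v\ge r^{10}$ be the least integer for which the condition in \eqref{equi} holds, with $Q$ the product of the moduli chosen so far. If $v$ is not a leaf, choose $q_v,b_v,h_v,W_v$ by Lemma \ref{gadget} with $R=N_v^d$. The moduli are pairwise coprime, so objects attached to different vertices are independent.

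Put $f_v=1$ at the leaves, and elsewhere
\[
f_v=\one_{W_v^c}f_{v0}+b_vf_{v1}.
\]
With $a_v=\nu\one_{W_v^c}$, the functions $Z_v=\nu f_v$ satisfy $Z_v=a_vZ_{v0}+h_vZ_{v1}$. We have $1\le\int(a_v+h_v)\le1+O(\eta^2)$, and the depth is at most $2r^3$. Hence $1\le\int f_v=\int Z_v\le2$. Also $\int(a_v^2+h_v^2)\le1-\eta/2$, so
\[
\int Z_v^2\le(1-\eta/2)\max_{i=0,1}\int Z_{vi}^2+8\eta.
\]
By induction $\int Z_v^2\le16$. The Paley--Zygmund inequality gives $\Pr(Z_v\ge\frac12)\ge\frac1{64}$.

A point $x$ determines a path from the root to a leaf $\ell$: turn right to $v1$ if $x\in W_v$, and left to $v0$ otherwise. With probability $1-o(1)$ as $r\to\infty$, all of the following hold:
\begin{itemize}
\item the path has $r$ right turns;
\item $x+[1,N_v^d]$ misses $W_v$ at each left turn $v$;
\item $a_v(x)\ge\frac12$ at every turn;
\item $Z_{v0}(x)\ge\frac12$ for at least $r/100$ right turns $v$.
\end{itemize}
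The first follows from Lemma \ref{gadget}(1) and Chebyshev's inequality. By parts (2) and (3), the next two fail with probability $O(r^3\eta^2)$. The last follows from Chebyshev's inequality, because these $Z_{v0}$ depend on disjoint subtrees off the path.

Let $f$ be the function at the root, and let $N=N_\ell$. The left turns come after $\ell$, so they have $N_v\ge N$. On $x+[1,N^d]$ we therefore have
\[
f\ge\sum_{v}\Big(\prod_{v'}b_{v'}\Big)\one_{W_v^c}f_{v0},
\]
where $v$ runs over the right turns, and $v'$ over the right turns made before $v$. Every vertex involved in this expression precedes $\ell$, so \eqref{equi} applies to it. As $h_{v'}(x)\ge1$, we obtain
\[
A_Nf(x)\ge\frac12\sum_va_v(x)Z_{v0}(x)\gtrsim r.
\]

We have $f\le2Q$, where $Q$ is now the product of all the moduli. If $d=1$, each vertex increases $\log^*$ of the running product by $O(1)$. If $d=2$, each vertex raises its logarithm to a bounded power. (The first modulus is bounded in terms of $r$ by Lemma \ref{gadget}.) In both cases $\psi_d(2Q)\lesssim r\log r$.

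Carry out the construction for a rapidly increasing sequence $r_k$, and put $F_k=kf/r_k$. Since $\alpha<1$, we can arrange that $\int F_k\psi_d(F_k)^\alpha\le2^{-k}$, while $A^*F_k\gtrsim k$ with probability tending to $1$. Then $F=\sup_kF_k$ satisfies $\int F\psi_d(F)^\alpha\le1$ and $A^*F=\infty$ almost everywhere. Each $A_NF$ is finite almost everywhere, so $\limsup_NA_NF=\infty$.
\end{proof}

\begin{thebibliography}{GLMWZ}
\small
\bibitem[Bo]{Bo} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989).
\bibitem[BM]{BM} Z. Buczolich, R. D. Mauldin, \emph{Divergent square averages}, Ann. of Math. 171 (2010).
\bibitem[Ca]{Ca} A. P. Calder\'on, \emph{Ergodic theory and translation-invariant operators}, Proc. Natl. Acad. Sci. USA 59 (1968).
\bibitem[Ch]{Ch} M. Christ, \emph{A weak type $(1,1)$ inequality for maximal averages over certain sparse sequences}, arXiv:1108.5664.
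\bibitem[EI]{EI} A. Eskenazis, P. Ivanisvili, \emph{Polynomial inequalities on the Hamming cube}, Probab. Theory Related Fields 178 (2020).
\bibitem[FH]{FH} K. Ford, H. Halberstam, \emph{The Brun--Hooley sieve}, J. Number Theory 81 (2000).
\bibitem[Fo]{Fo} J. Fornal, \emph{Pointwise ergodic theorem along primes of the form $x^2+ny^2$}, arXiv preprint, August 2025.
\bibitem[GLMWZ]{GLMWZ} M. G\"o\"os, S. Lovett, R. Meka, T. Watson, D. Zuckerman, \emph{Rectangles are nonnegative juntas}, SIAM J. Comput. 45 (2016).
\bibitem[GS]{GS} B. Green, M. Sawhney, \emph{New bounds for the Furstenberg--S\'ark\"ozy theorem}, arXiv:2411.17448.
\bibitem[HLV]{HLV} E. Haramaty, C. H. Lee, E. Viola, \emph{Bounded independence plus noise fools products}, SIAM J. Comput. 47 (2018).
\bibitem[Hu]{Hu} L. K. Hua, \emph{Additive Theory of Prime Numbers}, Amer. Math. Soc., 1965.
\bibitem[IW]{IW} A. Ionescu, S. Wainger, \emph{$L^p$ boundedness of discrete singular Radon transforms}, J. Amer. Math. Soc. 19 (2006).
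\bibitem[IK]{IK} H. Iwaniec, E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem[KLM]{KLM} N. Keller, N. Lifshitz, O. Marcus, \emph{Sharp hypercontractivity for global functions}, arXiv:2307.01356.
\bibitem[KMSZ]{KMSZ} D. Kosz, M. Mirek, W. S\l omian, J. Zhang, \emph{Remarks on the Ionescu--Wainger multiplier theorem}, arXiv:2606.12663.
\bibitem[LMR]{LMR} M. Lacey, H. Mousavi, Y. Rahimi, \emph{Endpoint $\ell^r$ improving estimates for prime averages}, arXiv:2101.10401.
\bibitem[LV]{LV} P. LaVictoire, \emph{Universally $L^1$-bad arithmetic sequences}, J. Anal. Math. 113 (2011).
\bibitem[Mo]{Mo} H. Mousavi, \emph{On the distribution of prime squares and its applications}, arXiv:2611.00485.
\bibitem[Na]{Na} R. Nair, \emph{On polynomials in primes and J. Bourgain's circle method approach to ergodic theorems II}, Studia Math. 105 (1993).
\bibitem[SW]{SW} E. M. Stein, N. J. Weiss, \emph{On the convergence of Poisson integrals}, Trans. Amer. Math. Soc. 140 (1969).
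\bibitem[Ta]{Ta} T. Tao, \emph{The Ionescu--Wainger multiplier theorem and the adeles}, Mathematika 67 (2021).
\bibitem[Tr]{Tr} B. Trojan, \emph{Endpoint estimates for the maximal function over prime numbers}, arXiv:1907.04753.
\bibitem[UZ]{UZ} R. Urban, J. Zienkiewicz, \emph{Weak type $(1,1)$ estimates for a class of discrete rough maximal functions}, Math. Res. Lett. 14 (2007).
\bibitem[Wi]{Wi} M. Wierdl, \emph{Pointwise ergodic theorem along the prime numbers}, Israel J. Math. 64 (1988).
\end{thebibliography}
\end{document}
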